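\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{mthm}{Theorem}
\newtheorem*{mcor}{Corollary}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\f}{\varphi}
\newcommand{\vep}{\varepsilon}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Kc}{\mathcal{K}}
\newcommand{\Tc}{\mathcal{T}}
\newcommand{\ind}{{\bf 1}}
\newcommand{\vol}{{\rm Vol}}
\newcommand{\psh}{{\rm PSH}}
\newcommand{\Amp}{{\rm Amp}}

\begin{document}
\title[Monge-Amp\`ere potentials outside a divisor]{The integrability threshold for Monge-Amp\`ere potentials outside a divisor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider a complex Monge-Amp\`ere equation on a compact K\"ahler manifold of dimension $n\geq2$, with a density $f$ that is smooth and positive outside a divisor $D$. If $f\in L(\log L)^p$ with $p>n-1$, or if $n=2$ and $f$ has finite entropy, we prove that the solution is continuous outside $D$, and smooth there off a closed set of measure zero. For every other $p$ the solution can be $-\infty$ on a dense set, even if $f$ is singular at one point only.
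\end{abstract}

\maketitle

\section{Introduction}

Let $(X,\omega)$ be a compact connected K\"ahler manifold of dimension $n\geq 2$, scaled so that $\int_X\omega^n=1$. A \emph{density} is a function $f\geq0$ with $\int_Xf\omega^n=1$. By \cite{GZ07,Din09} the equation
\begin{equation}\label{eq:MA}
(\omega+dd^c\f)^n=f\omega^n,\qquad \sup_X\f=0,
\end{equation}
has exactly one solution in the class $\Ec(X,\omega)$. We call it the \emph{potential} of $f$. It is smooth when $f$ is smooth and positive on $X$ \cite{Yau78}.

Suppose that $f$ is smooth and positive only outside a divisor $D$. Di Nezza and Lu \cite[Theorem 1]{DL} proved that $\f$ is smooth on $X\setminus D$ under their Condition $\Hc_f$, which asks that $f=e^{\psi^+-\psi^-}$ with $\psi^\pm$ quasi-plurisubharmonic and $\psi^-$ locally bounded outside $D$. Whether this condition can be dropped is Question 22 of \cite{DGZ16}. Versions of their theorem are now known on Hermitian manifolds \cite{GL23} and, for $L^p$ densities, in big classes \cite{GM26,Tru26}. They assume a similar decomposition of $\log f$, or a weighted lower bound on its Laplacian. The problem is not a local one: there are bounded local solutions with constant density and a dense set of discontinuities \cite{WW26}, and the recent Pogorelov estimate of \cite{HLT26} needs a gradient bound.

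In this article we assume nothing on the structure of $f$ near $D$, and we find exactly how integrable it must be for $\f$ to keep some regularity outside $D$. For $0\le f\in L^1(X)$ put
$$
m_f(t):=\int_{\{f>e^t\}}f\,\omega^n,\qquad I(f):=\int_0^{+\infty}m_f(t)^{\frac1{n-1}}\,dt .
$$
This is finite if $f\in L(\log L)^p$ with $p>n-1$. When $n=2$ it is the entropy $\int_Xf\log^+f\,\omega^2$.

Given an open set $U\subset X$, we say that $f$ satisfies Condition $\Kc(U)$ if it is locally bounded in $U$ and
$$
f\leq f_0+e^{-\phi},
$$
where $0\le f_0\in L^1(X)$, $I(f_0)<+\infty$, and $\phi$ is quasi-plurisubharmonic on $X$ and locally bounded in $U$. Condition $\Hc_f$ implies $\Kc(X\setminus D)$, with $f_0=0$.

\begin{mthm}\label{thm:1}
Let $f$ be a density satisfying $\Kc(U)$. Then its potential $\f$ is continuous on $U$. If $0<f\in\mathcal C^\infty(U)$, then $\f$ is smooth on an open subset of $U$ of full measure.
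\end{mthm}

Ko{\l}odziej's theorem \cite{Kol98} gives a continuous potential when $f\in L(\log L)^p$ with $p>n$, and radial examples show that $\f$ can be unbounded when $p\leq n$; see \cite{DGL21} for the case of finite entropy. Theorem \ref{thm:1} says that the critical exponent drops by one away from the singularities of $f$. The condition on $I$ cannot be weakened at all.

\begin{mthm}\label{thm:2}
Let $x_*\in X$, and let $m$ be a positive non-increasing function on $[0,+\infty)$ with $\int_0^{+\infty}m^{1/(n-1)}dt=+\infty$. There is a density $f$, smooth and positive on $X\setminus\{x_*\}$, with $m_f(t)\leq m(t)$ for $t\geq1$, whose potential is identically $-\infty$ on a holomorphic disc that is dense in $X$.
\end{mthm}

So the answer to \cite[Question 22]{DGZ16} is negative for every $X$ and every non-empty $D$, and the potential may even be unbounded in every open set. The choice $m(t)=((t+2)\log(t+2))^{1-n}$ gives the following.

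\begin{mcor}
Let $D$ be a non-empty divisor and $p\geq0$. Consider the densities in $L(\log L)^p$ that are smooth and positive on $X\setminus D$. The following are equivalent:
\begin{itemize}
\item[(a)] each of their potentials is continuous on $X\setminus D$, and smooth on an open subset of full measure;
\item[(b)] each of their potentials is bounded on some non-empty open set;
\item[(c)] $p>n-1$, or $n=2$ and $p=1$.
\end{itemize}
\end{mcor}

\noindent{\bf Remark.} Unlike \cite[Theorem 1]{DL}, Theorem \ref{thm:1} allows a closed exceptional set of measure zero, and we do not claim that this set is empty when $U=X\setminus D$. For a general $U$ it cannot be removed. Indeed, B{\l}ocki's solution $(1+|z_1|^2)|z'|^{2-2/n}$ \cite{Bl99}, glued into a chart by a regularized maximum, has a density in some $L^p(X)$, $p>1$, which is smooth and positive near some of its singular points.

\medskip

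The positive result persists in big classes. If $\theta$ is a smooth closed $(1,1)$-form whose class is big and $\int_Xf\omega^n=\vol(\theta)$, then $(\theta+dd^c\f)^n=f\omega^n$ has a unique normalized solution in $\Ec(X,\theta)$ \cite{BEGZ10}.

\begin{mthm}\label{thm:3}
If $U$ is contained in the ample locus of $\theta$ and $f$ satisfies $\Kc(U)$, then the conclusions of Theorem \ref{thm:1} hold for this solution.
\end{mthm}

The heart of the paper is the uniform estimate of Theorem \ref{thm:pole}. Given $x_0\in X$, we subtract from $\omega+dd^c\f$ a growing multiple of a form concentrated at $x_0$, and restore positivity by Berman's approximation of envelopes \cite{Ber19}. As in the Hele-Shaw flow \cite{RWN15}, this progressively removes mass from $f\omega^n$. We show that the rate of removal controls a mixed Monge-Amp\`ere measure of degree $n-1$ in the unknown. This is the source of the exponent $n-1$.

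Section \ref{sec:prelim} collects the tools. Theorem \ref{thm:1} is proved in Section \ref{sec:reg}, Theorem \ref{thm:2} in Section \ref{sec:sharp} and Theorem \ref{thm:3} in Section \ref{sec:big}.

\section{Preliminaries}\label{sec:prelim}

We write $dd^c=i\partial\bar\partial$, $\omega_u=\omega+dd^cu$ and $q=1/(n-1)$. Products of currents are non-pluripolar products. Integrals with no measure indicated, and $\vol$, refer to $\omega^n$. The letters $c,C$ denote positive constants that may change from line to line.

\subsection{Known results}
We refer to \cite{GZ17} for basic pluripotential theory. The $\omega$-psh functions $u$ with $\sup_Xu=0$ form a compact subset of $L^1$ which is bounded in $W^{1,1}$, and
\begin{equation}\label{eq:skoda}
\int_Xe^{-\alpha u}\leq C
\end{equation}
for some $\alpha,C>0$ depending only on $(X,\omega)$. If $u\in\Ec(X,\omega)$, its Lelong numbers vanish, so $e^{-bu}\in L^1$ for all $b>0$. If densities $f_j$ converge to $f$ in $L^1$ and almost everywhere, then their potentials converge in $L^1$ to that of $f$ \cite[\S3.3]{DL}.

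\begin{lem}\label{lem:dom}
Let $\f$ be the potential of $f$, $w\in\psh(X,\omega)$ and $\kappa>0$. If $\omega_w^n\geq(f+\kappa)\omega^n$ on $\{\f<w\}$, then $\f\geq w$.
\end{lem}
\begin{proof}
The comparison principle \cite[Corollary 2.3]{BEGZ10} shows that $\{\f<w\}$ has zero volume. An inequality between quasi-psh functions that holds almost everywhere holds everywhere.
\end{proof}

We also need Savin's theorem \cite{Sav07}, which gives the following when combined with Schauder estimates (see \cite{Wang13} for its use with this equation).

\begin{thm}[Savin]\label{thm:savin}
Let $v$ be smooth and strictly psh on the closed unit ball of $\C^n$. There is $\delta>0$, depending only on $n$, a bound for $\|v\|_{\mathcal C^4}$ and a positive lower bound for $dd^cv$, such that every continuous psh function $u$ with $(dd^cu)^n=(dd^cv)^n$ and $|u-v|\leq\delta$ is smooth near $0$.
\end{thm}

\subsection{The functional $I$}
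The function $m_f$ increases with $f$, and
$$
m_{cf}(t)=c\,m_f(t-\log c),\qquad m_{f+g}(t)\leq2m_f(t-\log2)+2m_g(t-\log2).
$$
Hence the non-negative integrable functions with $I<+\infty$ form a convex cone. It contains the non-negative functions of $L^2$. If $0\le c\leq1$ and $f+c$ is a density, then
\begin{equation}\label{eq:Iplus}
I(f+c)\leq1+2I(f).
\end{equation}
If $I(f)<+\infty$ and $\vol(E_j)\to0$, then $I(f\ind_{E_j})\to0$ by dominated convergence.

\subsection{Regularization}
For a function $u$ on $X$ we denote by $S_tu(x)$ the supremum of $u$ on the closed geodesic ball $B(x,e^{-t})$. Part (ii) below is a variant of Demailly's Legendre transform \cite{Dem94}, with the gluing method of \cite{BK07}.

\begin{lem}\label{lem:reg}
There is $C_0\geq1$, depending only on $(X,\omega)$, with the following properties.
\begin{itemize}
\item[(i)] If $u\in\psh(X,\omega)$ and $t\geq0$, then $\int_X(S_tu-u)\leq C_0e^{-t/2}$.
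\item[(ii)] Let $1/2\le b\leq1$, let $u\in\psh(X,b\omega)$ be continuous, and let $T\geq C_0$, $\lambda\geq e^{-T}$. There is a continuous $v\in\psh(X,(b+C_0\lambda)\omega)$ such that
$$
\Big|v-\inf_{t\geq T}\big(S_tu+\lambda(t-T)\big)\Big|\leq C_0\lambda .
$$
\end{itemize}
\end{lem}

\begin{proof}
Cover $X$ by finitely many coordinate balls $B_i'\Subset B_i''\Subset B_i$, the $B_i'$ being already a cover, with smooth potentials $h_i$ for $\omega$ near $\overline{B_i}$.

(i) For a negative subharmonic function, the supremum on a Euclidean ball of radius $r$ is at most $(1+\sqrt r)^{-2n}$ times the mean on the concentric ball of radius $\sqrt r$. Normalize $u$, apply this to $u+h_i-C$, and use the $W^{1,1}$ bound.

(ii) Near $\overline{B_i''}$ set
$$
v_i(x):=\inf_{t\geq T}\Big(\sup_{|y|\leq e^{-t}}(u+bh_i)(x+y)+\lambda(t-T)\Big)-bh_i(x).
$$
This function is continuous, and it is $b\omega$-psh by Kiselman's minimum principle \cite{Kis78}. Replacing Euclidean balls by geodesic balls shifts $t$ by a bounded amount, and $h_i$ varies by $O(e^{-T})$ on the balls in question. So $v_i$ differs from the infimum in the statement by at most $C'\lambda$. Choose smooth functions $-1\leq\zeta_i\leq0$ that equal $0$ on $B_i'$ and $-1$ near $\partial B_i''$. Then $v(x):=\max\{v_i(x)+3C'\lambda\zeta_i(x)\ |\ x\in B_i''\}$ has the required properties, because the $i$-th term does not attain the maximum near $\partial B_i''$.
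\end{proof}

\section{Regularity in the general case}\label{sec:reg}

\subsection{Uniform estimate}
Fix $x_0\in X$. Choose a coordinate ball $\{|z|<1\}$ centered at $x_0$, small enough that $d(\cdot,x_0)\leq|z|$, with bounds on the chart independent of $x_0$. Let $0\le\zeta\le1$ be a cut-off function supported in $\{|z|<1/2\}$ and equal to $1$ on $\{|z|\leq1/4\}$. For $0\leq r\leq1/4$ put
$$
g_r:=\gamma\,\zeta\log(|z|^2+r^2),
$$
where $0<\gamma\leq1/100$ is so small that $\omega_{g_r}\geq\omega/2$ for all $r$ and $x_0$. We have $g_0\leq g_r\leq0$ and $|\nabla g_r|\leq C/d(\cdot,x_0)$. If $0<r'\leq r$, then on $\{|z|\leq r\}$ we have $\omega_{g_r}\geq cr^{-2}\omega$, and the trace of $\omega_{g_{r'}}$ is at least $cr^{-2}$ since $n\geq2$. Therefore
\begin{equation}\label{eq:mass}
\int_{\{|z|\leq r\}}\omega_{g_{r'}}\wedge\omega_{g_r}^{n-1}\geq c_1>0,\qquad 0<r'\leq r\leq1/4 .
\end{equation}

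The next result makes no assumption on $f$ near $x_0$.

\begin{thm}\label{thm:pole}
Let $f$ be a density with $I(f)\leq A$, and let $\f$ be its potential. For every $x_0\in X$ there is $\psi\in\psh(X,\omega)$ such that
$$
\f\geq\psi+g_0\quad\text{on }X,\qquad\psi(x_0)\geq-C,
$$
where $C$ depends only on $(X,\omega)$ and $A$.
\end{thm}

In particular $\f$ is not identically $-\infty$ on any non-constant holomorphic disc, in contrast with Theorem \ref{thm:2}.

\begin{proof}
It is enough to treat smooth positive $f$ and to find, for each large integer $J$, a function $\psi\in\psh(X,\omega)$ with
\begin{equation}\label{eq:goal}
\psi\leq0,\qquad\f\geq\psi+g_0,\qquad S_{2^{J+1}}\psi(x_0)\geq-C .
\end{equation}
Indeed, by truncation, \eqref{eq:Iplus} and mollification, a general $f$ is the limit in $L^1$ and almost everywhere of smooth positive densities $f_J$ with $I(f_J)\leq2+2A$. Any $L^1$ cluster point of the corresponding functions $\psi_J$ then works, by Hartogs' lemma.

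So we assume that $\f$ is smooth with $\omega_\f>0$. We fix $J$ and put
$$
\mu:=\omega_\f^n,\qquad g:=g_{r'}\ \text{ with }r'=e^{-2^{J+1}},\qquad\Lambda:=e^{2^J}.
$$
In this proof $c$ and $C$ depend only on $(X,\omega)$ and $A$.

\smallskip
\noindent{\it Step 1: a scale function.}
Let $\tau(x)$ be the least non-negative integer such that
$$
(S_t\f-\f)(x)+(S_t(-g)+g)(x)\leq e^{-t/8}\quad\text{for all integers }t\geq\tau(x).
$$
Outside $B(x_0,2e^{-t/2})$ the second term is at most $Ce^{-t/2}$. Together with Lemma \ref{lem:reg}(i) this gives $\vol(\tau>t)\leq Ce^{-3t/8}$. Set
$$
F_*:=\tau+C_2(1+|\f|),
$$
where $C_2\geq1$ depends only on $(X,\omega)$ and is fixed in Step 3. By \eqref{eq:skoda}, $\vol(F_*>t)\leq Ce^{-2ct}$. Separating the points where $f\leq e^{ct}$ from the others, we get
\begin{equation}\label{eq:m0}
\mu(F_*>t)\leq m_0(t):=Ce^{-ct}+m_f(ct),\qquad\int_0^{+\infty}m_0^q\,dt\leq C .
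\end{equation}
The function $m_0$ is positive and non-increasing.

\smallskip
\noindent{\it Step 2: removing mass.}
Let $\beta\geq n+1$. For $0\leq\vep\leq1/2$, the Aubin-Yau theorem in the class $(1-\vep)\{\omega\}$ gives a unique smooth function $s=s_\vep$ such that
$$
\eta:=\omega_\f-\vep\omega_g-dd^cs>0,\qquad\eta^n=e^{-\beta s}\mu .
$$
It depends smoothly on $\vep$ by the implicit function theorem, and $s_0=0$. Put $\Gamma=\partial s/\partial\vep$. Differentiating the equation, we obtain
\begin{equation}\label{eq:nu}
\nu_\vep:=\beta\,\Gamma\,\eta^n=n\,(\omega_g+dd^c\Gamma)\wedge\eta^{n-1}.
\end{equation}
Evaluating at a minimum point shows that $\Gamma>0$, hence $s\geq0$. Since $\nu_\vep=\beta e^{-\beta s}(\partial s/\partial\vep)\,\mu$, we have the inequalities of measures
\begin{equation}\label{eq:avg}
\int_0^{1/2}\nu_\vep\,d\vep\leq\mu,\qquad\int_0^{1/2}s\,\nu_\vep\,d\vep\leq\frac\mu\beta .
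\end{equation}
If $H$ is continuous and $dd^cH\geq-R\eta$ for a constant $R\geq0$, then \eqref{eq:nu} and an integration by parts yield
\begin{equation}\label{eq:sweep}
n\int_XH\,\omega_g\wedge\eta^{n-1}=\int_XH\,d\nu_\vep-n\int_X\Gamma\,dd^cH\wedge\eta^{n-1}\leq\int_X\Big(H+\frac{nR}\beta\Big)d\nu_\vep .
\end{equation}

Now define
$$
\psi=\psi_\vep:=\f-s-\vep g-C_1,\qquad\text{so that}\quad\eta=(1-\vep)\omega+dd^c\psi .
$$
The function $\psi$ is $\omega$-psh, and $\int_X(\psi+C_1)\leq\int_X|g_0|$. We can therefore fix $C_1\geq0$, depending only on $(X,\omega)$, so that $\psi\leq-1$. Clearly $\f\geq\psi+g_0$.

Moreover $\sup_X\psi\geq-C$. Indeed $\int_Xe^{-\beta s}d\mu=(1-\vep)^n\geq2^{-n}$, so $\mu(s\leq1)\geq2^{-n-1}$. By \eqref{eq:m0}, the set $\{s\le1\}$ contains a point where $|\f|\leq C$.

Put $M(t):=S_t\psi(x_0)$. Applying \eqref{eq:skoda} on $B(x_0,e^{-t})$, we get
\begin{equation}\label{eq:M}
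-C(1+t)\leq M(t)\leq0 .
\end{equation}
It remains to choose $\beta$ and $\vep$ so that $M(2^{J+1})\geq-C$.

\smallskip
\noindent{\it Step 3: test functions.}
Let $k_0$ be the least integer with $2^{k_0}\geq10(C_0+1)$. For $k_0\leq k\leq J$ put
$$
\lambda_k:=\min\Big(\frac{M(2^k)-M(2^{k+1})}{2^k},\ \frac1{2C_0+2}\Big).
$$
By \eqref{eq:M}, $M(2^k)-M(2^{k+1})\leq C2^k\lambda_k$. Call $k$ \emph{active} if $\lambda_k\geq e^{-2^k/16}$. We claim that for each active $k$ there is a continuous function $F_k$ such that
\begin{equation}\label{eq:Fk}
dd^cF_k\geq-\Lambda\eta,\qquad F_k\leq F_*+C\Lambda s,\qquad\int_{\{F_k>2^{k-2}\}}\omega_g\wedge\eta^{n-1}\geq c_1\lambda_k^{n-1}.
\end{equation}

Write $N=2^k$, $\lambda=\lambda_k$, $r=e^{-2N}$ and $a=(2C_0+2)\lambda\leq1$. Apply Lemma \ref{lem:reg}(ii) to $\psi$ with $b=1-\vep$ and $T=N/2$. The resulting function $v$ satisfies $\psi-1\leq v\leq0$. Set
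$$
w:=(1-a)v+\lambda g_r,\qquad F_k:=\frac{w-\psi}\lambda .
$$
Then
\begin{equation}\label{eq:w}
(1-\vep)\omega+dd^cw\geq(a/2-C_0\lambda)\,\omega+\lambda\,dd^cg_r=\lambda\,\omega_{g_r}.
\end{equation}
Since $1/\lambda\leq\Lambda$, the first property in \eqref{eq:Fk} follows.

For the second, fix a point and take $t=\max(\tau,N/2)$. Since $s\geq0$ on $X$, at this point
$$
S_t\psi-\psi\leq e^{-t/8}+s\leq\lambda+s .
$$
Hence $(v-\psi)/\lambda\leq1+C_0+\tau+s/\lambda$. We also have $|v|\leq|\psi|+1\leq|\f|+s+C_1+1$. As $F_k\leq(v-\psi)/\lambda+(2C_0+2)|v|$, the second property holds for a suitable $C_2$ depending only on $C_0$ and $C_1$.

For the third, let $y\in\{|z|\leq r\}$, so that $\psi(y)\leq M(2N)$. If $t\leq N-1$, then $B(y,e^{-t})$ contains $B(x_0,e^{-N})$, and therefore $S_t\psi(y)\geq M(N)\geq\psi(y)+\lambda N$. If $t\geq N-1$, then $\lambda(t-N/2)\geq\lambda(N/2-1)$. Thus $v(y)-\psi(y)\geq\lambda(N/2-1-C_0)$. Since $v\leq0$ and $g_r\geq-N/25$, we get
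$$
F_k(y)\geq N/2-1-C_0-N/25>N/4 .
$$
So the set $E:=\{F_k>N/4\}=\{\psi<w-\lambda N/4\}$ contains $\{|z|\leq r\}$. The comparison principle for bounded $(1-\vep)\omega$-psh functions, with the extra closed positive factor $\omega_g$, and \eqref{eq:w} give
$$
\int_E\omega_g\wedge\eta^{n-1}\geq\int_E\omega_g\wedge\big((1-\vep)\omega+dd^cw\big)^{n-1}\geq\lambda^{n-1}\int_{\{|z|\leq r\}}\omega_g\wedge\omega_{g_r}^{n-1}.
$$
The claim now follows from \eqref{eq:mass}.

\smallskip
\noindent{\it Step 4: conclusion.}
Let $F$ be the maximum of $0$ and the functions $F_k$ with $k$ active. It satisfies the first two inequalities in \eqref{eq:Fk}. Define
$$
\chi(t):=\int_0^tm_0\big(\min(t',2^J)\big)^{q-1}dt' .
$$
Because $q\leq1$, this function is convex and increasing, with a Lipschitz constant $L$ that does not depend on $\beta$ or $\vep$. So $dd^c\chi(F)\geq-L\Lambda\eta$, and \eqref{eq:sweep} gives
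$$
\int_X\chi(F)\,\omega_g\wedge\eta^{n-1}\leq Q(\vep):=\int_X\Big(\chi(F_*)+CL\Lambda\big(s+\beta^{-1}\big)\Big)d\nu_\vep .
$$
We have $\chi'\leq m_0^{q-1}$, so \eqref{eq:m0} yields $\int_X\chi(F_*)\,d\mu\leq\int_0^{+\infty}m_0^q\,dt\leq C$. By \eqref{eq:avg},
$$
\int_0^{1/2}Q(\vep)\,d\vep\leq C+CL\Lambda/\beta .
$$
We fix $\beta\geq L\Lambda$, and then $\vep$ such that $Q(\vep)\leq C$.

Put $m_1(t):=\int_{\{F>t\}}\omega_g\wedge\eta^{n-1}$. We have shown that $\int_0^{2^J}m_0^{q-1}m_1\,dt\leq C$. Distinguishing the cases $m_1\leq m_0$ and $m_1>m_0$, we see that $m_1^q\leq m_0^q+m_0^{q-1}m_1$. Hence
$$
\int_0^{2^J}m_1^q\,dt\leq C .
$$
If $k$ is active, the third property in \eqref{eq:Fk} gives $2^k\lambda_k\leq C\int_{2^{k-3}}^{2^{k-2}}m_1^q\,dt$. If it is not, then $2^k\lambda_k\leq2^ke^{-2^k/16}$. Summing over $k$,
$$
M(2^{k_0})-M(2^{J+1})\leq C\sum_{k=k_0}^J2^k\lambda_k\leq C .
$$
Together with \eqref{eq:M} this proves \eqref{eq:goal}.
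\end{proof}

Where the density is under control, the pole $g_0$ can be removed.

\begin{cor}\label{cor:bound}
Let $K$ be a compact subset of an open set $U'\subset X$. If $f$ is a density with $I(f)+\int_{U'}f^2\leq A$, then its potential satisfies $\f\geq-C$ on $K$, where $C$ depends only on $(X,\omega)$, $K$, $U'$ and $A$.
\end{cor}

\begin{proof}
Let $x_0\in K$, and let $\psi$ be given by Theorem \ref{thm:pole}. Take a ball $B=\{|z|<r_0\}\Subset U'$, with $r_0$ independent of $x_0$. By \cite{Kol98} there is a psh function $v$ in $B$ with zero boundary values, $(dd^cv)^n=(f+1)\omega^n$ and $-C\leq v\leq0$. Choose $C'$ so that $g_0\geq-C'$ outside $\{|z|<r_0/2\}$. Then $\psi+v-C'\leq\f$ near $\partial B$. Hence the function $w$ equal to $\max(\f,\psi+v-C')$ in $B$, and to $\f$ elsewhere, is $\omega$-psh. On $\{\f<w\}$ we have $\omega_w^n\geq(dd^cv)^n$. Lemma \ref{lem:dom} gives $\f\geq w$, so $\f(x_0)\geq\psi(x_0)-C-C'$.
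\end{proof}

\subsection{Continuity}
Let $f$ be a density satisfying $\Kc(U)$, with potential $\f$. We may assume that $\phi\leq0$. Fix a compact set $K$ and an open set $U'$ with $K\subset U'\Subset U$.

\begin{lem}\label{lem:sub}
There is a constant $C_K$ with the following property. Let $\vep>0$, and let $(u_j)$ be a decreasing sequence of quasi-psh functions with $\omega+dd^cu_j\geq\vep\omega$. Put $E_j=\{\f<u_j\}$, and assume that $\vol(E_j)\to0$ and $\int_{E_1}e^{-2\phi}<+\infty$. Then for each large $j$ there is $\rho\in\psh(X,\omega)$ such that
$$
\rho\leq0\ \text{ on }X,\qquad\rho\geq-C_K\ \text{ on }K,\qquad\f\geq u_j+\vep\rho .
$$
\end{lem}

\begin{proof}
Put $G_j=\vep^{-n}f\ind_{E_j}$. Since $f\ind_{E_1}$ is bounded by the sum of $f_0$ and an $L^2$ function, $I(G_1)$ is finite. So for large $j$,
$$
\int_XG_j+I(G_j)+\int_{U'}G_j^2\leq\frac12 .
$$
Let $\rho$ be the potential of the density $G_j+1-\int_XG_j$. By \eqref{eq:Iplus} and Corollary \ref{cor:bound}, $\rho\geq-C_K$ on $K$, with $C_K$ depending only on $(X,\omega)$, $K$ and $U'$. Let $w=u_j+\vep\rho$. The set $\{\f<w\}$ is contained in $E_j$, and there $\omega_w^n\geq\vep^n\omega_\rho^n\geq(f+\vep^n/2)\,\omega^n$. We conclude by Lemma \ref{lem:dom}.
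\end{proof}

\begin{prop}\label{prop:cont}
The function $\f$ is continuous on $K$.
\end{prop}

\begin{proof}
Choose $a>0$ with $a\,dd^c\phi\geq-\omega/4$. We first apply Lemma \ref{lem:sub} with $u_j=a\phi-j$ and $\vep=1/4$. On $E_1$ we have $e^{-2\phi}\leq e^{-2\f/a}$, which is integrable; this way of absorbing $\phi$ comes from \cite{DL}. For some $j$, the function $\psi_0:=a\phi+\rho/4-j-1$ is bounded on $K$ and satisfies
$$
\omega+dd^c\psi_0\geq\omega/2,\qquad\psi_0\leq\min(\f-1,a\phi).
$$

Next let $\f_j$ be smooth $\omega$-psh functions decreasing to $\f$ \cite{BK07}. Fix $0<\vep<1/2$ and put $u_j=(1-2\vep)\f_j+2\vep\psi_0$. The sets $E_j$ decrease to a subset of $\{\f=-\infty\}$. On $E_1$ we have $\f\leq2\vep a\phi+C$, so $e^{-2\phi}$ is integrable there. For large $j$, Lemma \ref{lem:sub} gives
$$
\f_j\geq\f\geq\f_j+2\vep(\psi_0-\f_j)-\vep C_K\geq\f_j-C\vep\quad\text{on }K,
$$
with $C$ independent of $\vep$ and $j$. Thus $\f_j\to\f$ uniformly on $K$.
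\end{proof}

\subsection{Smoothness almost everywhere}
This step is local. As in \cite{ASS12}, we apply Savin's theorem at the points where the solution is twice differentiable. To find such points we use the complex form of the Alexandrov-Bakelman-Pucci estimate, which goes back to Cheng and Yau (see \cite{Bl05}). In this subsection $|\cdot|$ also denotes Lebesgue measure.

\begin{prop}\label{prop:ae}
Let $u$ be a continuous psh function in an open subset of $\C^n$, with $(dd^cu)^n=f(dd^c|z|^2)^n$ and $f$ smooth and positive. Then $u$ is smooth on an open subset of full measure.
\end{prop}

\begin{proof}
We work in a relatively compact ball $B$. Let $\Tc$ be the set of $x\in B$ for which there are a constant $C$ and an affine function $\ell_x$ with $\ell_x(x)=u(x)$ and $u\geq\ell_x-C|\cdot-x|^2$ in $B$. It is a countable union of compact sets.

\smallskip
\noindent{\it Step 1: $\Tc$ has full measure.}
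Let $w_\vep$ be the largest psh function in $B$ lying below $u-\vep|z|^2$, and let $K_\vep=\{w_\vep=u-\vep|z|^2\}$. The measure $(dd^cw_\vep)^n$ is carried by $K_\vep$. There it is at most $(dd^cu)^n$, because $w_\vep+\vep|z|^2\leq u$ with equality on $K_\vep$. Since $w_\vep\to u$ uniformly as $\vep\to0$ and $f>0$, we get $|B\setminus K_\vep|\to0$. By Lebesgue's density theorem, it suffices to show that $\Tc$ has positive lower density at each point $x\in K_\vep$.

Let $B_r=B(x,r)\Subset B$. As $u$ is continuous, a mollification $h$ of $w_\vep$ at a small scale is a smooth psh function near $\overline{B_r}$ with $w_\vep\leq h\leq u-\vep|z|^2+\vep r^2/4$. Put
$$
v:=u-h-\vep|z|^2+\vep|z-x|^2 .
$$
Then $v(x)\leq0$, $v\geq3\vep r^2/4$ on $\partial B_r$, and $dd^cv\leq dd^cu$. Let $Z$ be the set of points of $\overline{B_r}$ at which $v$ has a supporting affine function on $\overline{B_r}$ with slope of norm at most $\vep r/4$. Every such slope occurs, and $Z\subset B_r$. Thus $Z\subset\Tc$.

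If $u$ is smooth, then on $Z$ the real Hessian of $v$ is non-negative, and
$$
\det D^2v\leq C(\det v_{j\bar k})^2\leq Cf^2 .
$$
The area formula for $\nabla v$ then gives $|Z|\geq c(\vep r)^{2n}$, where $c$ depends only on $n$ and $\sup_Bf$. In general, $u$ is the uniform limit on $\overline{B_r}$ of smooth solutions of the same equation, obtained by smoothing the boundary values \cite{CKNS85}. The upper limit of the corresponding contact sets lies in $Z$, so the same bound holds by Fatou's lemma.

\smallskip
\noindent{\it Step 2: $u$ is twice differentiable almost everywhere.}
For almost every $x\in\Tc$, the measure $\Delta u$ has mass $O(r^{2n})$ on $B(x,r)$. The non-negative subharmonic function $u-\ell_x+C|\cdot-x|^2$ vanishes at $x$, so its mean on $B(x,2r)$ is $O(r^2)$. Hence its supremum on $B(x,r)$ is $O(r^2)$. Up to a null set, $B$ is therefore a countable union of compact sets $Y$ such that $|u-\ell_x|\leq C_Y|\cdot-x|^2$ in $B$ for all $x\in Y$.

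The functions
$$
u^+:=\inf_{x\in Y}\big(\ell_x+C_Y|\cdot-x|^2\big),\qquad u^-:=\sup_{x\in Y}\big(\ell_x-C_Y|\cdot-x|^2\big)
$$
are semiconcave and semiconvex respectively, and $u^-\leq u\leq u^+$ with equality on $Y$. By Alexandrov's theorem both have second order expansions almost everywhere. At a density point of $Y$ the two expansions agree, so $u$ has one as well.

\smallskip
\noindent{\it Step 3: smoothness.}
Let $x$ be a point where $u$ has a second order expansion, with affine part $\ell_x$. As $r\to0$, the functions $u_r(z)=r^{-2}(u-\ell_x)(x+rz)$ converge uniformly on the closed unit ball to a psh quadratic polynomial $P$. By continuity of the Monge-Amp\`ere operator, $\det P_{j\bar k}=f(x)>0$.

Let $P_r$ solve the Dirichlet problem in the unit ball with density $f(x+rz)$ and boundary values $P$. It is smooth, and $P_r\to P$ in $\mathcal C^4$ by the implicit function theorem. For small $r$, Theorem \ref{thm:savin} applies to $u_r$ and $P_r$. So $u$ is smooth near $x$.
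\end{proof}

\subsection{Proof of Theorem \ref{thm:1}}
Continuity on $U$ follows from Proposition \ref{prop:cont}. If $0<f\in\mathcal C^\infty(U)$, apply Proposition \ref{prop:ae} in charts of $U$ to the sum of $\f$ and a local potential of $\omega$. \qed

\section{Nowhere bounded solutions}\label{sec:sharp}

Let $m$ be as in Theorem \ref{thm:2}. By Forstneri\v c and Winkelmann \cite{FW05}, there is a holomorphic map $\Phi:\D\to X$ with dense image. We push the potential down along this disc by concentrating mass near a small piece of it, in the spirit of \cite{DP04}.

\begin{lem}\label{lem:bump}
Let $O\subset X$ be open and non-empty, and let $L,\delta>0$. There is a smooth function $h\geq0$ with compact support in $O$ such that
$$
\int_Xh\leq\delta,\qquad m_h(t)\leq\delta\,m(t+1)\quad(t\geq0),
$$
and such that the potential $\f$ of any density $f\geq h$ satisfies $\f\circ\Phi\leq-L$ on $\{|\xi|\leq1/2\}$.
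\end{lem}

\begin{proof}
Choose $\xi_0$ with $\Phi(\xi_0)\in O$ and $\Phi'(\xi_0)\neq0$. For small $\sigma>0$ there are coordinates $(z,w)\in\C\times\C^{n-1}$ on an open subset of $O$, defined near $\{|z|\leq2,\ |w|\leq1\}$, in which $\Phi(\xi_0+\sigma z)=(z,0)$. Let $h_0\leq0$ be a smooth potential of $\omega$ there.

Fix $R>0$. Let $b$ be a smooth convex non-decreasing function on $(-\infty,0]$, linear near $0$, with $b(0)=0$ and $b=-R$ near $-\infty$. Put
$$
V:=R|z|^2+b(\log|w|),\qquad h\,\omega^n:=\zeta(z)\,(dd^cV)^n,
$$
where $0\le\zeta\le1$ has compact support in $\{|z|<2\}$ and equals $1$ on $\{|z|\leq1\}$. Then $V$ is smooth and psh, and $h$ is smooth with compact support in $O$.

Let $\f$ be the potential of a density $f\geq h$, and let $\Omega=\{|z|<1,\ |w|<1\}$. The function $\max(\f+h_0,V)$ is bounded and psh in $\Omega$, and its Monge-Amp\`ere measure dominates that of $V$. On $\partial\Omega$ we have $V\geq0\geq\f+h_0$. The comparison principle gives $\f+h_0\leq V$ in $\Omega$. Thus
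$$
\f\circ\Phi\leq C-3R/4\quad\text{on }\{|\xi-\xi_0|\leq\sigma/2\}.
$$
After adding a potential of $\Phi^*\omega$, the function $\f\circ\Phi$ is subharmonic and negative on any given relatively compact subdisc of $\D$. By the two-constants theorem, $\f\circ\Phi\leq C-cR$ on $\{|\xi|\leq1/2\}$, where $c$ and $C$ are independent of $R$, $b$ and $f$. We fix $R$ so that $C-cR\leq-L$.

It remains to choose $b$. Write $\ell(t)=b'(-t)$, and assume that $\ell\leq1$ and $|\ell'|\leq1$. A direct computation gives a constant $C_R\geq1$, independent of $b$, such that
$$
h\leq C_R|w|^{2-2n},\qquad\int_{\{|w|\leq e^{-t}\}}h\leq C_R\,\ell(t)^{n-1}.
$$
Let $B=\max(2n-2,\,1+\log C_R)$ and let $\delta'>0$ be small. Mollify the function
$$
t\mapsto\delta'\,m\big(B\max(t,2)+2B\big)^q\,\ind_{\{t\leq T\}}
$$
with a fixed smooth kernel supported in $[-1,1]$, and call the result $\ell$. Since $\int m^q=+\infty$, we can choose $T\geq2$ so that $\int_0^{+\infty}\ell=R$. On $[0,+\infty)$ the function $\ell$ is non-increasing, constant near $0$ and compactly supported, and it satisfies $\ell,|\ell'|\leq1$ and $\ell(t)\leq\delta'm(Bt+B)^q$. It therefore defines an admissible $b$.

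Given $s\geq0$, the set $\{h>e^s\}$ lies in $\{|w|\leq e^{-t}\}$ with $t=(s-\log C_R)^+/(2n-2)$, and $Bt+B\geq s+1$. Hence
$$
m_h(s)\leq C_R\,\delta'^{\,n-1}m(s+1),\qquad\int_Xh\leq C_R\,\delta'^{\,n-1}m(0).
$$
Taking $\delta'$ small finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:2}]
Choose pairwise disjoint non-empty open sets $O_j\subset B(x_*,1/j)\setminus\{x_*\}$, $j\geq1$. Let $h_j$ be given by Lemma \ref{lem:bump} with $O=O_j$, $L=j$ and $\delta=2^{-j-1}$. Put $f=c+\sum_jh_j$, where $c\in[1/2,1]$ is chosen so that $f$ is a density. The sum is locally finite outside $x_*$, so $f$ is smooth and positive there.

If $t\geq1$ and $f(x)>e^t$, then $h_j(x)>e^{t-1}$ and $f(x)\leq2h_j(x)$ for some $j$. So $m_f(t)\leq2\sum_jm_{h_j}(t-1)\leq m(t)$.

Finally, the potential of $f$ satisfies $\f\circ\Phi\leq-j$ on $\{|\xi|\leq1/2\}$ for every $j$. Being quasi-subharmonic, $\f\circ\Phi$ is identically $-\infty$ on $\D$.
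\end{proof}

\section{The case of big classes}\label{sec:big}

\begin{proof}[Proof of Theorem \ref{thm:3}]
Proposition \ref{prop:ae} is local, so only continuity has to be proved. Let $V_\theta$ be the largest non-positive $\theta$-psh function. We use three known facts.
\begin{itemize}
\item There is a quasi-psh function $\psi_1\leq V_\theta$, smooth on $\Amp(\theta)$, with $\theta+dd^c\psi_1\geq3\kappa\omega$ for some $\kappa>0$ \cite{Bou04}.
\item If $h$ is smooth, the largest $\theta$-psh function $P_\theta(h)$ below $h$ is continuous on $\Amp(\theta)$ \cite{DT24}.
\item Since $\f$ has full mass, for each $b>1$ there is a $\theta$-psh function $w\leq b\f-(b-1)V_\theta$ \cite[Lemma 4.3]{DDL21}.
\end{itemize}
The last fact gives $b(V_\theta-\f)\leq-w$. By \eqref{eq:skoda}, $e^{-\alpha w}$ is integrable for some $\alpha>0$ that does not depend on $b$. So $e^{b(V_\theta-\f)}\in L^1$ for all $b>0$.

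The comparison principle of \cite{BEGZ10} holds in big classes, so Lemma \ref{lem:dom} remains true with $\theta$ in place of $\omega$. Lemma \ref{lem:sub} then holds, with the same proof, when $\theta+dd^cu_j\geq\vep\omega$. The auxiliary function $\rho$ is still an $\omega$-psh potential.

Choose $a>0$ with $a\,dd^c\phi\geq-\kappa\omega$, and apply this lemma to $u_j=\psi_1+a\phi-j$ with $\vep=\kappa$. On $E_1$ we have $e^{-2\phi}\leq e^{2(V_\theta-\f)/a}$, which is integrable. We obtain a function $\psi_0=\psi_1+a\phi+\kappa\rho-j-1$, bounded on $K$, with
$$
\theta+dd^c\psi_0\geq\kappa\omega,\qquad\psi_0\leq\min(\f-1,\,V_\theta+a\phi).
$$
Let $h_j$ be smooth functions decreasing to $\f$, and put $\f_j=P_\theta(h_j)$. These functions are continuous on $K$, decrease to $\f$, and satisfy $\f_j\leq V_\theta+C$. For $0<\vep<1$ take $u_j=(1-\vep)\f_j+\vep\psi_0$, so that $\theta+dd^cu_j\geq\vep\kappa\omega$. Again $\vol(E_j)\to0$. On $E_1$ we have $\f\leq V_\theta+\vep a\phi+C$, so $e^{-2\phi}$ is integrable there. The lemma gives $\f\geq\f_j-C\vep$ on $K$ for large $j$, with $C$ independent of $\vep$. Hence $\f$ is continuous on $K$.
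\end{proof}

\end{document}
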